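# Unique continuation for the vacuum Einstein equations at timelike boundaries: an extension of the Chruściel–Delay theorem and a nonlinear counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chruściel and Delay proved that two stationary Einstein metrics with the same Cauchy data on a timelike boundary are isometric near it. We prove a local version which allows ergoregions and allows the two metrics to have different Killing fields. Our main result is that a hypothesis is needed on *both* metrics. In every spacetime dimension at least four, we construct a smooth non-flat vacuum spacetime which is flat on one side of a timelike hyperplane. We also construct an asymptotically anti-de Sitter vacuum spacetime which has the Fefferman–Graham expansion of planar AdS but is not locally AdS.

## 1. Introduction

Let $g$ be a smooth Lorentzian metric in dimension $n+1$ with $\operatorname{Ric}(g)=\frac{2\Lambda}{n-1}g$ and timelike boundary $\Sigma$. Do the Cauchy data, that is, the two fundamental forms of $\Sigma$, determine $g$ near $\Sigma$?

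### Previous results

- Chruściel and Delay [CD, Theorems 1.1 and 1.4] proved uniqueness for two metrics that are stationary with respect to the same timelike field, when $\Sigma$ has compact cross-sections. They treated both finite and AdS conformal boundaries, extending Riemannian results of Biquard [B] and Anderson–Herzlich [AH].
- The method of Alexakis [A] and Ionescu–Klainerman [IK2] gives unique continuation across strongly pseudoconvex hypersurfaces. Given a Killing field, pseudoconvexity is needed only in the null directions orthogonal to it [IK1, IK3]. This is still the criterion used in recent work such as [R].
- Holzegel and Shao [HS] proved uniqueness from an AdS conformal boundary without stationarity, under their generalised null convexity criterion. They conjectured that some geometric condition is necessary. The general problem is stated in [S].
- For the Einstein equations, counterexamples are known across *null* hypersurfaces [IK2]. Across timelike hypersurfaces, Alinhac–Baouendi [AB] and Guisset–Shao [GS] gave counterexamples for *linear* wave equations with specially chosen potentials. Métivier's counterexamples [M] to a nonlinear Holmgren theorem are not wave equations; see the discussion in [LL].

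I know of no earlier counterexample for the Einstein equations at a timelike boundary, finite or conformal.

### New results

Write $g=dx^2+\gamma(x)$, $x\ge0$, in Gaussian coordinates, and put $\mathrm{II}=\frac12\partial_x\gamma|_{x=0}$. Call $g$ **admissible at** $p\in\Sigma$ if near $p$ it has Killing fields $K_1,\dots,K_r$ ($r\ge0$), tangent to $\Sigma$, such that
$$\mathrm{II}(X,X)<0\quad\text{for every nonzero null }X\in T_p\Sigma\text{ orthogonal to all the }K_a .$$
If some $K_a$ is timelike at $p$, this condition is vacuous.

**Theorem 1.** *Let $n\ge2$. Let $g,\tilde g$ be Einstein metrics with the same $\Lambda$, smooth up to $\Sigma$, with the same Cauchy data near $p$. If each is admissible at $p$, then they coincide near $p$ in Gaussian coordinates.*

This contains [CD, Theorem 1.1]. It is local, it allows null and spacelike Killing fields, and it assumes no relation between the Killing fields of $g$ and those of $\tilde g$. The proof adapts the technique of [A, IK1, IK2].

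The main result is the next one. Let $y=(t,z)\in\mathbb R\times\mathbb T^{n-1}$ with $\mathbb T=\mathbb R/2\pi\mathbb Z$, and let $\eta=-dt^2+|dz|^2$. The set
$$\Omega=\{(x,t,z):0\le x<1,\ xt^2<1/20\}$$
is a one-sided neighbourhood of the whole boundary $\{x=0\}$.

**Theorem 2.** *Let $n\ge3$ and $\kappa\in\{0,1\}$. There is a family of Lorentzian metrics $\gamma=\gamma_{ij}(x,y)dy^idy^j$, smooth on $\Omega$, such that:*

1. *$g=x^{-2\kappa}(dx^2+\gamma)$ satisfies $\operatorname{Ric}(g)=-\kappa n\,g$ for $x>0$;*
2. *$\gamma-\eta$ vanishes to infinite order at $x=0$;*
3. *the Weyl tensor of $g$ does not vanish identically near any boundary point.*

Thus $g$ has the same data as the static metric $g_0=x^{-2\kappa}(dx^2+\eta)$, which is flat for $\kappa=0$ and locally AdS for $\kappa=1$. Both uniqueness theorems of [CD] fail if only one metric is assumed stationary. The theorem of [HS] fails if the convexity criterion is dropped.

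**Corollary.** *Take $\kappa=0$ and extend $g$ by the flat metric to $x<0$.*

*(a) The Killing field $\partial_t$ of $\{x<0\}$ has no Killing extension across any point of $\{x=0\}$.*

*(b) In spacetime dimension at least five, local uniqueness can fail for two vacuum metrics sharing a spacelike Killing field tangent to $\Sigma$.*

For (a), an extension would make $g$ admissible, and hence flat near that point by Theorem 1. For (b), take the product with a line. The case of a spacelike Killing field in dimension four, without convexity, is not decided here.

### Idea of the construction

By Holmgren's theorem, the linearised equations at the flat metric have unique continuation modulo gauge, so the example must be nonlinear. We construct approximate solutions which equal $g_0$ for $x\le x_k$, where $x_k\downarrow0$. To correct the error without reaching $x=0$, one must remove finitely many linear obstructions (§5). We cancel them with the effective stress-energy of high-frequency gravitational waves travelling parallel to the boundary in a new thin layer (§6). A Carleman estimate handles the interaction with the earlier layers (§7).

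The use of accumulating layers of waves comes from [AB], and the cancellation of errors by quadratic oscillations from Nash [N]. The effective stress-energy is that of Isaacson [I] and Burnett [Bu]; see also [HL]. Section 7 is a quantitative Runge argument in the spirit of [RS].

## 2. Basic identities

Let $g=g[\gamma]=x^{-2\kappa}(dx^2+\gamma)$. The indices $i,j,l$ are tangential, a prime denotes $\partial_x$, and $\partial^{\le j}$ denotes all coordinate derivatives of order at most $j$. Put
$$S=\operatorname{Ric}-\tfrac{2\Lambda}{n-1}g,\qquad G=S-\tfrac12(\operatorname{tr}S)g,$$
and let $\mathfrak G$ denote the contravariant coordinate components of $|\det g|^{1/2}G$.

**The tangential equations.** Define $\mathcal E(\gamma)^{ij}=-2x^{-2\kappa}\mathfrak G^{ij}$. Then
$$\mathcal E(\gamma)=\mathcal M\gamma''+\big(\text{a function of }x,\gamma,\partial\gamma,\partial_y^2\gamma\big).\tag{2.1}$$
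Here $\mathcal M=\mathcal M(x,\gamma)$ is a nonzero multiple of $h\mapsto(h-(\operatorname{tr}_\gamma h)\gamma)^\sharp$, so it is invertible. Moreover, $\mathcal E$ is the Euler–Lagrange expression of twice the Einstein–Hilbert action, viewed as a functional of $\gamma$. Its linearisation at any $\gamma$ is therefore formally self-adjoint for $dx\,dy$.

**The Bianchi identity.** Since $\Gamma^j_{xx}=\Gamma^x_{xj}=0$, we have
$$\begin{aligned}\partial_x\mathfrak G^{xj}+2\Gamma^j_{xi}\mathfrak G^{xi}&=-\partial_i\mathfrak G^{ij}-\Gamma^j_{il}\mathfrak G^{il},\\ \partial_x\mathfrak G^{xx}+\Gamma^x_{xx}\mathfrak G^{xx}&=-\partial_i\mathfrak G^{xi}-\Gamma^x_{ij}\mathfrak G^{ij}.\end{aligned}\tag{2.2}$$
This triangular system of ODEs determines all of $\mathfrak G$ from $\mathcal E$ and initial values.

**The wave–transport system** (compare [A, IK2]). Take an orthonormal coframe $\vartheta^a$ which contains $x^{-\kappa}dx$ and is parallel along the $x$-lines. Its connection forms satisfy $\omega_x=0$. Cartan's equations give
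$$\partial_x\vartheta^a_i=\omega_i{}^a{}_b\vartheta^b_x,\qquad\partial_x\omega_i{}^a{}_b=R^a{}_{bcd}\vartheta^c_x\vartheta^d_i.$$
The second Bianchi identity gives, schematically, $\Box_g\mathrm{Riem}=\nabla^2S+\mathrm{Riem}*\mathrm{Riem}$. Let $Z=(\vartheta_i,\omega_i)$, let $R$ and $S$ stand for frame components, and put $\Box=\partial_x^2+\gamma^{ij}\partial_i\partial_j$. Then
$$\partial_xZ=F_1(x,Z,R),\qquad \Box R=F_2(x,\partial^{\le1}Z,\partial^{\le1}R,\partial^{\le2}S),\tag{2.3}$$
where $F_1,F_2$ are polynomials in their arguments, $x^{-\kappa}$ and $\vartheta^{-1}$.

**A Carleman inequality.** Let $\bar g=dx^2+\gamma$, let $\varphi,\mu$ be real functions, and let $V=e^{\sigma\varphi}u$ with $u\in C_c^\infty$ real. With all operations taken with respect to $\bar g$,
$$\begin{aligned}\int|e^{\sigma\varphi}\Box_{\bar g}u-2\sigma\mu V|^2\ge\int\Big[&4\sigma(\nabla^2\varphi+\mu\bar g)(\nabla V,\nabla V)\\&+4\sigma^3(\nabla^2\varphi-\mu\bar g)(\nabla\varphi,\nabla\varphi)V^2\\&-\sigma\,\Box_{\bar g}(\Box_{\bar g}\varphi+2\mu)\,V^2\Big].\end{aligned}\tag{2.4}$$
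Indeed, the expression being squared is the sum of $\Box_{\bar g}V+\sigma^2\bar g(\nabla\varphi,\nabla\varphi)V$ and $-2\sigma\nabla\varphi\cdot\nabla V-\sigma(\Box_{\bar g}\varphi+2\mu)V$. After integration by parts, the right side is twice their inner product.

## 3. Proof of Theorem 1

Here $\kappa=0$. A Killing field tangent to $\Sigma$ preserves the normal geodesics. In Gaussian coordinates it is therefore tangential and independent of $x$.

**Lemma 3.** *Let $g$ be admissible at $p$. Suppose the smooth vector-valued functions $u,v$ vanish to infinite order on $\Sigma$ and satisfy*
$$|\Box u|+|\partial_x\partial^{\le1}v|\le C\big(|\partial^{\le1}u|+|\partial^{\le1}v|\big),\qquad|K_au|\le C|u|.$$
*Then $u=v=0$ near $p$.*

*Proof.* Extend $\gamma$ smoothly, and $u,v$ by zero, to $x<0$. Finsler's lemma says that if a quadratic form $Q_1$ is positive on the nonzero zeros of a quadratic form $Q_2$, then $Q_1+\mu Q_2>0$ for some real $\mu$. Applying it twice gives constants $\mu,C$ with
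$$-\mathrm{II}+\mu\gamma+C\sum(K_a^\flat)^2>0\quad\text{on }T_p\Sigma.$$
Choose coordinates with $y(p)=0$ and let $\varphi=-x+\frac12(|\mu|+1)x^2-\epsilon|y|^2$. For small $\epsilon>0$, at $p$ we have
$$\nabla^2\varphi+\mu g+C\sum(K_a^\flat)^2>0,\qquad(\nabla^2\varphi-\mu g)(\nabla\varphi,\nabla\varphi)>0,\qquad K_a\varphi=0.$$
So for $f$ supported close to $p$ and $\sigma$ large, (2.4) gives
$$\sigma^{3/2}\|e^{\sigma\varphi}f\|+\sigma^{1/2}\|e^{\sigma\varphi}\partial f\|\le C\|e^{\sigma\varphi}\Box f\|+C\sigma^{1/2}\sum\|e^{\sigma\varphi}K_af\|.$$
Integration by parts also gives $\sigma\|e^{\sigma\varphi}f\|\le C\|e^{\sigma\varphi}\partial_xf\|$.

Let $\chi$ be a cutoff equal to $1$ near $p$. Apply the first inequality to $\chi u$ and the second to $\chi\partial^{\le1}v$, and add. All terms on the right are absorbed except those supported in $\operatorname{supp}d\chi\cap\{x\ge0\}$, where $\varphi\le-c<0=\varphi(p)$. Letting $\sigma\to\infty$ proves the lemma. ∎

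Fix one coframe along $\Sigma$. By (2.1), Einstein metrics in Gaussian form with the same Cauchy data have the same Taylor series on $\Sigma$. So do their quantities $Z$ and $R$. By parallel transport, regard $R$ as an $x$-dependent tensor on the bundle $T\Sigma\oplus\mathbb R$.

Let $\mathfrak k$ be the finite-dimensional Lie algebra of germs at $p$ of vector fields on $\Sigma$ preserving the Cauchy data. It contains the $K_a$. Extend $X\in\mathfrak k$ independently of $x$, and let $\phi_\epsilon$ be its flow. The metrics $\phi_\epsilon^*g$ are Einstein and have the same Cauchy data. Hence the $\epsilon$-derivatives $(\dot Z_X,\dot R_X)$ at $\epsilon=0$ vanish to infinite order on $\Sigma$. They solve the linearisation of (2.3) with $S=0$.

By naturality $\dot R_X=L_XR$, where $L$ is the Lie derivative. Since $L_{K_a}R=0$,
$$L_{K_a}\dot R_X=\dot R_{[K_a,X]}.$$
Lemma 3 therefore applies to $u=(\dot R_X)$ and $v=(\dot Z_X)$, with $X$ running through a basis of $\mathfrak k$. It follows that every element of $\mathfrak k$ is Killing for $g$ near $p$.

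The same holds for $\tilde g$. In particular $L_{K_a}(R-\tilde R)=0$. By (2.3), Lemma 3 now applies to $u=R-\tilde R$ and $v=Z-\tilde Z$. Hence $g=\tilde g$ near $p$. ∎

## 4. The iteration for Theorem 2

From now on $\Lambda=-\kappa n(n-1)/2$. We fix a large integer $A=A(n)$, and then a large $k_0$. For $k\ge k_0$ put
$$x_k=k^{-1/8},\qquad\delta_k=e^{-k^A},\qquad\lambda_k=\exp(k^{A-3/4}),$$
$$\Omega_k=\{0<x<1,\ xt^2<\tfrac1{20}+\tfrac1k\}.$$
Let $\ell_k$ be the power of $2$ in $[k,2k)$, and let $Y_k=(\mathbb R/2\pi\ell_k\mathbb Z)\times\mathbb T^{n-1}$. Its frequencies are $\xi=(\xi_t,\xi_z)\in\ell_k^{-1}\mathbb Z\times\mathbb Z^{n-1}$.

A **polynomial of degree $\nu$** on $Y_k$ is a sum $\sum_{|\xi|\le\nu}u_\xi(x)e^{i\xi\cdot y}$ with smooth coefficients. It is also a polynomial on $Y_{k+1}$. Write $\Pi_\nu$ for Fourier truncation to $|\xi|\le\nu$, and set
$$\|u\|_{j,U}=\max_{i\le j}\sup_U|\partial_x^iu|.$$
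We omit $U$ when the supremum is over the whole domain. Tensors are real unless written as complex Fourier modes.

**Proposition 4.** *There are $\gamma_k$, $k\ge k_0$, with $\gamma_{k_0}=\eta$, such that:*

*(i) $\gamma_k$ is a polynomial of degree $\lambda_k$ on $Y_k$, equals $\eta$ for $x\le x_k$, and satisfies $\|\mathcal E(\gamma_k)\|_{10,\Omega_k}\le\delta_k$;*

*(ii) $\gamma_{k+1}-\gamma_k=W_k+u_k$, where $W_k,u_k$ are polynomials of degree $\lambda_{k+1}$, $W_k$ is supported in $x_{k+1}<x<x_k$, and $\|W_k\|_{12}\le\delta_k^{0.4}$, $\|u_k\|_{12}\le\delta_k^{0.9}$.*

### Conventions for the inductive step

Suppose $\gamma_k$ has been constructed. Write $\delta,\lambda,Y$ for $\delta_k,\lambda_k,Y_k$, and put
$$I=[x_k/2,1],\qquad d=(x_k-x_{k+1})/4,\qquad N=k^{A+1},\qquad s=k^3,$$
$$B=\exp(k^{A-2}),\qquad\nu_j=B^j\lambda,\qquad\sigma=k^{A-1/4}.$$
We work on $I\times Y$. The part of $\Omega_k$ over $I$ lies in $|t|<k$, so we regard it as a subset of $I\times Y$.

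Constants $C,c>0$ may depend on $n$, on $A$ and on a fixed number of derivatives, but not on $k$. Exponents denoted $C_*$ are **independent of $A$** as well. For each fixed $C$ and large $k$,
$$\begin{gathered}k^C\ll B,\qquad B^C\lambda\ll\lambda_{k+1}\le\lambda^2,\qquad\lambda^C\ll e^{\sigma x_k^2},\\ e^{C\sigma}\ll\delta^{-1},\qquad k^C\delta/\lambda\ll\delta_{k+1}.\end{gathered}\tag{4.1}$$
A quantity is **negligible** if it is $O(\delta^M)$ for every $M$. Both $e^{-N}$ and $(2/B)^s$ are negligible. A tangential derivative of a polynomial of degree $\lambda^2$ costs at most a factor $\lambda^C$.

A function $a(x,t)$ is **slow** if $|\partial^\alpha a|\le k^{C(1+|\alpha|)}$ for $|\alpha|\le3N$. All cutoffs below are built from fixed Gevrey functions at scales at least $k^{-C}$, so they are slow.

### Frequency weights

For $\nu\in\{\nu_1,\nu_3\}$ let
$$w_\nu(\xi)=(1+|\xi|/\nu)^s,\qquad|a|_\nu=\sum_\xi w_\nu(\xi)|a_\xi|.$$
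This norm is taken at fixed $x$. We also write $w_\nu$ for the Fourier multiplier. Since $w_\nu$ is even and submultiplicative, $|\cdot|_\nu$ is a Banach algebra norm, and $w_\nu^{\pm1}aw_\nu^{\mp1}$ has norm at most $|a|_\nu$ on $L^2(Y)$. We need four further facts.

*Commutators.* The mean value theorem gives
$$\Big|\frac{w_\nu(\tilde\xi)}{w_\nu(\xi)}-1\Big|\le\frac{s|\xi-\tilde\xi|}{\nu+|\tilde\xi|}\,w_\nu(\xi-\tilde\xi).$$
By Young's inequality,
$$\|(w_\nu^{-1}aw_\nu-a)V\|_{L^2}\le Cs\,|\partial_ya|_\nu\,\|(\nu+|D_y|)^{-1}V\|_{L^2}.\tag{4.2}$$

*Truncation.* If $|u|_\nu$ or $\|w_\nu u\|_{H^{-M}(Y)}$ is $O(\lambda^C)$, with $M$ fixed, then $u-\Pi_{B\nu}u$ is negligible, together with any fixed number of $y$-derivatives. Also, splitting the Fourier series at $|\xi|=\nu_2$ gives
$$|\partial_y^\alpha u|_{\nu_3}\le\lambda^C\sup|u|+(2/B)^s|\partial_y^\alpha u|_{\nu_1}.\tag{4.3}$$

*Slow functions.* If $a$ is slow and periodic, then
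$$|a|_\nu\le Ck\max_{j\le2}\sup|\partial_t^ja|+\text{negligible}.\tag{4.4}$$
To see this, integrate by parts twice for $|\xi|\le\lambda$, where $w_\nu\le e$, and $N$ times for $|\xi|>\lambda$. The same holds for derivatives of $a$ of fixed order.

*The background.* By (i) and (ii) at the earlier steps, for $i\le12$,
$$|\partial_x^i\partial_y^\alpha(\gamma_k-\eta)(x)|_\nu\le C_\alpha\sum_{j\ge k_0,\ x_{j+1}<x}\delta_j^{1/3}.\tag{4.5}$$
The right side is at most $\varepsilon x^3$, where $\varepsilon\to0$ as $k_0\to\infty$. For $x\le2x_k$ it is at most $\delta^c$, because then $j+1>k/256$. Power series give the same bounds for $\gamma_k^{-1}-\eta^{-1}$ and $|\det\gamma_k|^{\pm1/2}-1$.

**Lemma 5.** *(a) There is a polynomial $E$ of degree $\nu_2$, supported in $x\ge x_k$, with $\sup|E|\le2\delta$ and $\|E\|_{10}\le k^C\delta$, such that $\|E-\mathcal E(\gamma_k)\|_{10,\Omega_{k+1}}$ is negligible.*

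*(b) On $\Omega_{k+1}$, $\mathfrak G(\gamma_k)$ agrees with a tensor whose derivatives of order at most $4$ are $O(\lambda^C\delta)$ in $|\cdot|_{\nu_3}$.*

*Proof.* Let $\theta=\theta(xt^2)$ be a cutoff equal to $1$ on $\Omega_{k+1}$ and supported where $xt^2<\frac1{20}+\frac1k$. Then $\|\theta\mathcal E(\gamma_k)\|_{10}\le k^C\delta$. By (4.4) and (4.5), $|\partial_x^i\partial_y^\alpha(\theta\mathcal E(\gamma_k))|_{\nu_1}\le k^C$ for $i\le10$. So $E=\Pi_{\nu_2}(\theta\mathcal E(\gamma_k))$ satisfies (a).

By (4.3), the same derivatives are $O(\lambda^C\delta)$ in $|\cdot|_{\nu_3}$. Solve (2.2) with $\theta\mathcal E$ in place of $\mathcal E$ and with zero data at $x_k$. The coefficients have norm $O(1/x)$, so Gronwall's inequality loses only powers of $k$. The solution equals $\mathfrak G$ on $\Omega_{k+1}$, because that set is preserved when $x$ decreases. ∎

## 5. The linearised equation at the model

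In §§5–6 tangential indices are moved with $\eta$. Let $\mathcal L_0$ be the linearisation of $\mathcal E$ at $\eta$, and put
$$\rho=x^{-\kappa(n-1)},\qquad P=\rho^{-1}\partial_x\rho\,\partial_x+\eta^{ij}\partial_i\partial_j,\qquad q=q(\xi)=|\xi_z|^2-\xi_t^2.$$
For a variation $h$ of $\gamma$, set $H=\operatorname{tr}h$ and $b_j=\partial^ih_{ij}$. The Gauss, Codazzi and Riccati equations give, in coordinate components,
$$\begin{aligned}-2\dot S_{xx}&=H''-\kappa x^{-1}H',\\ 2\dot S_{xj}&=(b_j-\partial_jH)',\\-2\dot S_{ij}&=Ph_{ij}-\partial_ib_j-\partial_jb_i+\partial_i\partial_jH-\kappa x^{-1}H'\eta_{ij}.\end{aligned}\tag{5.1}$$
Also $(\mathcal L_0h)_{ij}=-2\rho\dot G_{ij}$. Call $h$ **TT** if $H=0$ and $b=0$. In that case $\mathcal L_0h=\rho Ph$.

If $\xi$ is a frequency of $Y$ with $q>0$, then $q\ge\ell_k^{-2}$. Let $\pi_\xi$ be the $\eta$-orthogonal projection onto the space $TT_\xi$ of trace-free symmetric tensors on $\xi^\perp$. By (5.1), $\pi_\xi\mathcal L_0=\rho P\pi_\xi$ on the mode $\xi$. The map $\xi\mapsto q^2\pi_\xi$ is a polynomial of degree four. It is the symbol of a tangential differential operator $\mathcal C$ whose range consists of TT tensors.

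**Lemma 6 (beams).** *Given $C_0$, there is $C_1$ with the following property. Let $\xi\in\mathbb R\times\mathbb Z^{n-1}$ satisfy $|q(\xi)|\le k^{C_0}$ and $k^{C_1}\le|\xi|\le\lambda^2$. Let $a_0$ be slow, with constant $C_0$, on $I\times\{|t|\le2k\}$.*

*Then there is a complex polynomial $\psi$ of degree $2|\xi|$, with the single $z$-frequency $\xi_z$, whose support in $x$ lies in that of $a_0$. It satisfies $\|\psi\|_j\le k^C$ for each fixed $j$. On $|t|\le k$,*
$$e^{-i\xi\cdot y}\psi=a_0+O(k^C/|\xi|),\qquad P\psi=-2i\xi_te^{i\xi\cdot y}\partial_ta_0+\text{negligible},$$
*and both relations may be differentiated any fixed number of times.*

*Proof.* We have $P(e^{i\xi\cdot y}a)=e^{i\xi\cdot y}(\mathcal D-2i\xi_t\partial_t)a$, where $\mathcal D=\rho^{-1}\partial_x\rho\partial_x-\partial_t^2-q$. Put
$$\mathcal K=(2i\xi_t)^{-1}\int_0^t\mathcal D,\qquad a=\sum_{j<N}\mathcal K^ja_0.$$
The sum telescopes:
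$$(\mathcal D-2i\xi_t\partial_t)a=-2i\xi_t\partial_ta_0+\mathcal D\mathcal K^{N-1}a_0.$$
Let $Q$ be a large power of $k$ and set $|a|_{(M)}=\max_{|\alpha|\le M}Q^{-|\alpha|}\sup|\partial^\alpha a|$. Then $|a_0|_{(3N)}\le k^{C_0}$. For $M\le3N$, Leibniz' rule gives
$$|\mathcal Da|_{(M-2)}\le CQ^2|a|_{(M)},\qquad|\mathcal Ka|_{(M-2)}\le CkQ^2|\xi_t|^{-1}|a|_{(M)}.$$
Choose $C_1$ so that $|\xi_t|\ge|\xi|/2\ge Q^4$. The last factor is then at most $1/e$. This proves both relations for $e^{i\xi\cdot y}a$, and gives $|a|_{(N)}\le2k^{C_0}$.

Multiply by a cutoff equal to $1$ on $|t|\le k$ and supported in $|t|<2k$, and periodise. By integration by parts, the coefficient at time frequency $\tau$ is at most $k^C(2Q/|\tau-\xi_t|)^{N/2}$, as are its $x$-derivatives of fixed order. Discarding the frequencies with $|\tau-\xi_t|>|\xi|$ therefore makes a negligible change. ∎

For $q(\xi)>0$, let $\phi_\xi$ solve
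$$(\rho\phi')'=q\rho\phi\tag{5.2}$$
with $\phi_\xi(1)=0$ and $\phi_\xi'(1)=-1$. It is positive and decreasing on $(0,1)$. Define the **obstruction**
$$\mathrm{ob}_\xi(f)=\int_I\phi_\xi\,\pi_\xi f_\xi\,dx\in TT_\xi .$$

**Lemma 7.** *There is $C_1$ such that the following holds with $\Xi=\{\xi:q(\xi)>0,\ |\xi|\le k^{C_1}\}$. Let $f$ be a polynomial of degree $\nu_2$, supported in $x\ge x_k-d$, with $\|f\|_{10}\le\lambda^C\delta$. Suppose $\mathrm{ob}_\xi(f)=0$ for all $\xi\in\Xi$.*

*Then there is a polynomial $h$ of degree $2\nu_2$, supported in $x\ge x_k-3d$, such that $\|h\|_{12}\le\lambda^{C'}\delta$ and $\|\mathcal L_0h-f\|_{10,\{|t|\le k\}}$ is negligible.*

*Proof.* There are at most $\lambda^C$ modes. We treat them separately and take the real part at the end. Put $a=x_k-d$. On each mode, $\mathcal L_0h=f$ is a nondegenerate second-order ODE system, by (2.1). For its solutions, a bound $O(\lambda^C\delta)$ on $\sup|h|$ implies one on $\|h\|_{12}$, by interpolation and the equation. For $q>0$ we split $f_\xi=(1-\pi_\xi)f_\xi+\pi_\xi f_\xi$.

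*Case 1: $q\le0$, or $q>0$ and $\pi_\xi f_\xi=0$.* Solve the ODE with zero data at $a$. The linearisation of (2.2) bounds $\dot G$, and hence $\dot S$, by $\lambda^C\delta$. The first two equations of (5.1) give the same bound for $H$, $H'$ and $b$.

If $q\le0$, the third equation bounds $Ph$, and the energy $|h_\xi'|^2-q|h_\xi|^2$ then bounds $h$. If $q>0$, then $\pi_\xi h_\xi$ solves (5.2) with zero data, so it vanishes. Thus $h_\xi$ is a linear function of $H_\xi$ and $b_\xi$, with coefficients $O(\lambda^C)$.

*Case 2: $q>0$ and $f_\xi\in TT_\xi$.* Solve $(\rho h_\xi')'-q\rho h_\xi=f_\xi$ on $I$ with Dirichlet conditions. The maximum principle gives $|h_\xi|\le q^{-1}\sup|f_\xi|$. Green's formula gives
$$\mathrm{ob}_\xi(f)=-(\rho\phi_\xi h_\xi')(x_k/2).$$
If $\xi\in\Xi$, it follows that $h_\xi=0$ for $x\le a$, and we are done.

Otherwise, for $x\le a$ write $h_\xi=\phi(x)h_\xi(a)$, where $\phi$ solves (5.2) with $\phi(x_k/2)=0$ and $\phi(a)=1$. Since $\rho'\le0$, the maximum principle gives $0\le\phi\le e^{\sqrt q(x-a)}$. Multiply $h_\xi$ by a cutoff $\chi$ equal to $0$ for $x\le a-2d$ and to $1$ for $x\ge a-d$. This creates the error
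$$\rho\,e^{i\xi\cdot y}([P,\chi]\phi)\,h_\xi(a).$$
If $\sqrt q\ge N/d$, this error is negligible.

If $\sqrt q<N/d$, differentiating (5.2) shows that $\phi$ is slow. Apply Lemma 6 to $a_0=t[P,\chi]\phi$. This application fixes $C_1$, independently of $f$. Adding the TT tensor $(2i\xi_tq^2)^{-1}\mathcal C(\psi\,h_\xi(a))$ cancels the error on $|t|\le k$, up to a negligible term. ∎

## 6. Cancelling the obstructions with gravitational waves

**Lemma 8.** *There are polynomials $W,h_0,F$ of degree $\nu_1$, supported in $x\ge x_k-d$, with $W$ supported in $x<x_k$, such that*
$$\|W\|_{12}\le\lambda^C\delta^{1/2},\qquad\|h_0\|_{12}+\|F\|_{10}\le\lambda^C\delta,$$
$$\mathrm{ob}_\xi(E+F)=0\quad(\xi\in\Xi),$$
$$\|\mathcal E(\eta+W)+\mathcal L_0h_0-F\|_{10,\{|t|\le k\}}\le k^C\delta/\lambda.\tag{6.1}$$

*Proof.* Write $G(g_0+u)=G_1u+G_2(u,u)+O(u^3)$, with lower indices and with $G_2$ symmetric and bilinear. Put $2a\odot b=a\otimes b+b\otimes a$. The asymptotic formulas below hold on $|t|\le k$, with any fixed number of $x$-derivatives.

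*Step 1: one wave.* Fix a slow bump function $\beta(x)$ supported in $(x_k-d,x_k)$, with maximum $1$. Let $\zeta\in\mathbb Z^{n-1}$ satisfy $\lambda/2\le|\zeta|\le k^C\lambda$. Put $\mathbf e=\zeta/|\zeta|$ and $\Phi=|\zeta|t+\zeta\cdot z$. Since $n\ge3$, we can choose a unit vector $\mathbf m\perp\zeta$ in $\mathbb R^{n-1}$. We identify these vectors with covectors.

Lemma 6, with $a_0=\beta$ and after division by $|\zeta|$, gives a polynomial
$$\psi=|\zeta|^{-1}e^{i\Phi}\big(\beta+O(k^C/\lambda)\big)$$
with $P\psi$ negligible. The tensor
$$W[\zeta,\mathbf m]=2\,\mathbf m\odot(\partial_{\mathbf e}\psi\,dt+\partial_t\psi\,\mathbf e)$$
is exactly TT. So $G_1(x^{-2\kappa}W[\zeta,\mathbf m])$ is negligible, by (5.1).

To compute the quadratic terms we change gauge, using the vector field $X[\zeta,\mathbf m]=\psi\,\partial_{\mathbf m}$:
$$\begin{aligned}U[\zeta,\mathbf m]&:=x^{-2\kappa}W[\zeta,\mathbf m]-L_{X[\zeta,\mathbf m]}g_0\\&=2x^{-2\kappa}\mathbf m\odot\big(-\psi'dx+(\partial_{\mathbf e}-\partial_t)\psi\,(dt-\mathbf e)\big)\\&=x^{-2\kappa}|\zeta|^{-1}e^{i\Phi}\big(-2\beta'\,\mathbf m\odot dx+O(k^C/\lambda)\big).\end{aligned}\tag{6.2}$$
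The last error term is a function of $(x,t)$ whose derivatives of fixed order obey the same bound.

*Step 2: superposition.* For $\xi\in\Xi$, the space $\xi^\perp$ is Lorentzian of dimension at least two. A quadratic form vanishing on its null cone is a multiple of the metric. By duality, the squares of its null covectors span $TT_\xi$.

Fix such a basis for the covector $dz^1$, and transport it by a Lorentz transformation with entries $O(|\xi|/\sqrt q)$. After rescaling, we obtain a basis of $TT_\xi$ consisting of tensors $p\otimes p$ with $p=dt+\mathbf e$ and $|\mathbf e|=1$. Its coordinate functionals have norm at most $k^C$.

Do this for one $\xi$ from each pair $\pm\xi\in\Xi$. List the resulting pairs as $(\xi_j,p_j)$, $j\ge2$, with $p_j=dt+\mathbf e_j$. There are at most $k^C$ of them, and $\eta(p_j,\xi_j)=0$.

Choose $\zeta_j\in\mathbb Z^{n-1}$ within distance $n$ of $j\lambda\mathbf e_j$, and put $\tilde\zeta_j=\zeta_j+(\xi_j)_z$. Since $(\xi_j)_t=\mathbf e_j\cdot(\xi_j)_z$, the corresponding phases satisfy
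$$\tilde\Phi_j-\Phi_j=\xi_j\cdot y+O(k^C/\lambda).\tag{6.3}$$
Choose unit vectors $\mathbf m_j\perp\zeta_j$ and $\tilde{\mathbf m}_j\perp\tilde\zeta_j$ which differ by $O(k^C/\lambda)$.

To ensure that the final metric is nontrivial, we add one unpaired wave with index $j=1$. For it we take $\xi_1=0$, $c_1=0$, $\mathbf e_1=dz^1$, $\zeta_1=\lfloor\lambda\rfloor\mathbf e_1$ and $\mathbf m_1=dz^2$. For complex constants $|c_j|\le k^C$, to be chosen in Step 4, set
$$W=\delta^{1/2}\operatorname{Re}\sum_j\big(W[\zeta_j,\mathbf m_j]+c_jW[\tilde\zeta_j,\tilde{\mathbf m}_j]\big).$$
Define $X$ and $U$ by the same linear combination.

*Step 3: the effective stress-energy.* Expand $-2\rho\,G_2(U,U)_{ij}$ into interactions of the individual waves and their conjugates. Call a term *resonant* if it pairs a wave with the conjugate of a wave having the same index. Every other term has $z$-frequency of length at least $\lambda/2$. The sum $F_{\rm osc}$ of the nonresonant terms is therefore a polynomial with no modes in $\Xi$.

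By (6.2), in a resonant term the contributions in which fewer than two derivatives fall on the phases are $O(k^C\delta/\lambda)$. The remaining coefficient is the same as in flat space. It is $\beta'^2$ times a polynomial in the normalised phase gradients and the polarisations. For two waves with the same index, these arguments agree up to $O(k^C/\lambda)$.

The coefficient can therefore be read off from a single plane wave $dx^2+\eta+2f(p\cdot y)\,\mathbf m\odot dx$. Let $\mathsf g=\begin{pmatrix}1&f\\f&1\end{pmatrix}$, and for this computation let primes denote derivatives in $p\cdot y$. The scalar curvature is zero, and
$$\begin{aligned}\operatorname{Ric}&=\Big(-\tfrac12\operatorname{tr}(\mathsf g^{-1}\mathsf g'')+\tfrac14\operatorname{tr}\big((\mathsf g^{-1}\mathsf g')^2\big)\Big)p\otimes p\\&=\big(ff''+\tfrac12f'^2+\text{higher order}\big)\,p\otimes p.\end{aligned}$$
For $f=\cos$, the quadratic term has mean $-\frac14p\otimes p$. Using (6.3), we conclude that the tangential part of $-2\rho\,G_2(U,U)$ equals $F+O(k^C\delta/\lambda)$, where
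$$F=F_{\rm osc}+\tfrac12\delta\rho\beta'^2\sum_j|1+c_je^{i\xi_j\cdot y}|^2\,p_j\otimes p_j.\tag{6.4}$$

*Step 4: choice of the amplitudes.* For each selected $\xi$, the condition $\mathrm{ob}_\xi(E+F)=0$ reads
$$\frac\delta2\Big(\int\phi_\xi\rho\beta'^2dx\Big)\sum_{j:\,\xi_j=\xi}c_j\,p_j\otimes p_j=-\mathrm{ob}_\xi(E).$$
The function $\phi_\xi$ is decreasing, $\beta$ is supported in $x<x_k$, and $E$ is supported in $x\ge x_k$. Hence the integral is at least $\phi_\xi(x_k)$, while $|\mathrm{ob}_\xi(E)|\le k^C\delta\,\phi_\xi(x_k)$. So there is a solution with $|c_j|\le k^C$. The condition at $-\xi$ follows by conjugation.

*Step 5: return to the original gauge.* Apply the diffeomorphism covariance of $G$ to $g_0+\epsilon U$ and the time-$\epsilon$ flow of $X$. At order $\epsilon^2$ this gives
$$G_2(x^{-2\kappa}W,x^{-2\kappa}W)+G_1U_2=G_2(U,U)+L_XG_1U,$$
where $U_2=L_XU+\frac12L_X^2g_0$. The last term on the right is negligible.

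For any vector field $\hat X$,
$$(L_{\hat X}g_0)_{xx}=2x^{-\kappa}(x^{-\kappa}\hat X^x)',\qquad(L_{\hat X}g_0)_{xi}=x^{-2\kappa}\big(\eta_{ij}\partial_x\hat X^j+\partial_i\hat X^x\big).$$
Integrating in $x$ from $x_k-d$, we find $\hat X$ such that $U_2+L_{\hat X}g_0=x^{-2\kappa}h_0$ with $h_0$ tangential. This $h_0$ has the required support, degree and size. Since $G_1L_{\hat X}g_0=0$,
$$\big(\mathcal E(\eta+W)+\mathcal L_0h_0\big)_{ij}=-2\rho\,G_2(U,U)_{ij}+O(\lambda^C\delta^{3/2}).$$
Together with Step 3, this proves (6.1). ∎

## 7. The linearised equation at $\gamma_k$

Let $\mathcal L$ be the linearisation of $\mathcal E$ at $\gamma_k$. The difference $\mathcal L-\mathcal L_0$ is extremely small for $x\le2x_k$. This allows us to correct for it by a linear argument.

**Lemma 9.** *Let $h_1$ be a polynomial of degree $2\nu_2$ with $\|h_1\|_{12}\le\lambda^C\delta$, and put $f=(\mathcal L_0-\mathcal L)h_1$. There is a polynomial $h_2$ of degree $\nu_4$, supported in $x>x_{k+1}$, with*
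$$\|h_2\|_{12}\le\delta^{0.95},\qquad\|\mathcal Lh_2-f\|_{10,\Omega_{k+1}}\le\delta/\lambda.$$

*Proof.* Fix a nondecreasing Gevrey function $\varpi$ with $\varpi(u)=u$ for $u\le1/10$ and $\varpi(u)=1$ for $u\ge1$. Put
$$\varphi=x^2\big(1+\varpi(xt^2)\big).$$
This defines a slow function on $I\times Y$ with $x^2\le\varphi\le2x^2$ and $\varphi'\ge2x$. Let $w=w_{\nu_3}$, and define
$$D=\{x_k/2<x<1,\ \max(x,x_{k+1})\,t^2<\tfrac1{20}+\tfrac1{k+1}\},$$
$$[u]_j=\sum_{|\alpha|\le j}\|w^{-1}e^{\sigma\varphi}\partial^\alpha u\|_{L^2(I\times Y)}.$$
Multiplication by $a$ has norm at most $\sup_x|a|_{\nu_3}$ with respect to $[\cdot]_0$.

*Step 1: two Carleman estimates.* We claim that, if $A$ is large,
$$\sigma[u]_j\le k^{C_*}[\partial_xu]_j\qquad\text{if }u=0\text{ near }x=1,\tag{7.1}$$
$$\sigma^{1/2}[u]_1\le k^{C_*}[\Box u]_0\qquad\text{if }u\in C_c^\infty(D).\tag{7.2}$$
Put $V=w^{-1}e^{\sigma\varphi}u$.

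It suffices to prove (7.1) for $j=0$. We have $w^{-1}e^{\sigma\varphi}\partial_xu=V'-\sigma w^{-1}\varphi'wV$. Pair this with $-V$. The boundary term at $x_k/2$ is nonnegative, and $\varphi'\ge x_k$. By (4.2), $w^{-1}\varphi'w-\varphi'$ has norm at most $k^C/\nu_3$. This proves (7.1).

On $\{xt^2\le1/10\}$ we have $\varphi=x^2+x^3t^2$, so
$$\varphi_{xx}\ge2,\qquad\varphi_{tt}=2x^3,\qquad\varphi_{xt}^2=36x^4t^2\le0.9\,\varphi_{xx}\varphi_{tt}.$$
The flat Hessian of $\varphi$ is thus at least $c_0(dx^2+x^3dt^2)$, with $c_0$ an absolute constant. Take $\mu=c_1x^3$ with $c_1>0$ small, and $\bar g=dx^2+\gamma_k$. By (4.5), for an absolute constant $c_2>0$,
$$\nabla^2\varphi+\mu\bar g\ge c_2x^3(dx^2+|dy|^2),\qquad(\nabla^2\varphi-\mu\bar g)(\nabla\varphi,\nabla\varphi)\ge c_2x^2.$$

Let $P_\sigma=e^{\sigma\varphi}\Box e^{-\sigma\varphi}$ and $\|V\|_*=\|\partial V\|+\sigma\|V\|$. Let $\theta_0(xt^2)$ be a fixed cutoff equal to $1$ for $xt^2\le1/15$ and supported in $xt^2<1/10$. For large $A$, inequality (2.4) gives
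$$\sigma^{1/2}\|\theta_0V\|_*\le k^{C_*}\|P_\sigma\theta_0V\|\le k^{C_*}\big(\|P_\sigma V\|+\|V\|_*\big).$$
Both $wV$ and $w\partial V$ are supported where $\theta_0=1$. So (4.2), with $a=\theta_0$, gives $\|V\|_*\le C\|\theta_0V\|_*$. The variable second-order coefficients of $P_\sigma$ multiply only tangential derivatives, so (4.2) also gives
$$\|P_\sigma V-w^{-1}P_\sigma wV\|\le k^{C_*}\|V\|_*.$$
Finally, $\|w^{-1}P_\sigma wV\|=[\Box u]_0$ and $[u]_1\le k^{C_*}\|V\|_*$. Since $\sigma=k^{A-1/4}$, the error terms are absorbed for large $A$. This proves (7.2).

*Step 2: an estimate for $\mathcal L$.* We claim that every tangential symmetric tensor $v\in C_c^\infty(D)$ satisfies
$$[v]_0\le\lambda^C\big([\mathcal Lv]_4+\delta[v]_4\big).\tag{7.3}$$

For $g[\gamma_k]$, use the parallel coframe equal to $x^{-\kappa}(dx,dy^i)$ for $x\le x_k$. For $g[\gamma_k+\epsilon v]$, use the parallel coframe which agrees with this one near $x=1$. Dots denote $\epsilon$-derivatives at $\epsilon=0$.

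For $x>x_k/2$, all dotted quantities vanish outside $D$ and near $x=1$. Near $x=x_k/2$ the metrics have constant curvature, and the components of that curvature tensor are the same in every orthonormal frame. Hence $\dot R\in C_c^\infty(D)$.

By (4.5) and the parallel transport equation, the coefficients of the linearisation of (2.3), and their first derivatives, are $O(k^{C_*})$ in $|\cdot|_{\nu_3}$. So (7.1) and (7.2) give
$$\sigma[\dot Z]_1+\sigma^{1/2}[\dot R]_1\le k^{C_*}\big([\dot Z]_1+[\dot R]_1+[\dot S]_2\big).$$
For large $A$ the first two terms on the right are absorbed. Since $v$ is a linear function of $\dot\vartheta$, we obtain $[v]_0\le k^C[\dot S]_2$.

Next linearise (2.2), noting that $\dot{\mathfrak G}^{ij}=-\frac12x^{2\kappa}(\mathcal Lv)^{ij}$. The terms $\dot\Gamma\,\mathfrak G$ are controlled by Lemma 5(b). Applying (7.1) to the two equations in turn, and absorbing, gives
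$$[\dot{\mathfrak G}^{xj}]_3+[\dot{\mathfrak G}^{xx}]_2\le\lambda^C\big([\mathcal Lv]_4+\delta[v]_4\big).$$
In the same way, the linearised parallel transport equation gives $[\dot\vartheta]_2\le k^C[v]_3$. The frame components $\dot S$ are linear combinations of $\dot{\mathfrak G}$ and $\mathfrak G\,\dot\vartheta$. This proves (7.3).

The absorptions in Steps 1 and 2 involve only exponents $C_*$, and they fix $A$.

*Step 3: duality.* The norm dual to $[\cdot]_0$ is $[f]^*=\|we^{-\sigma\varphi}f\|_{L^2}$. The functions $e^{-\sigma(\varphi-x^2)}$ and $e^{\sigma(\varphi-2x^2)}$ are slow, so (4.4) gives
$$|e^{-\sigma\varphi}|_{\nu_3}\le k^Ce^{-\sigma x^2},\qquad|e^{\sigma\varphi}|_{\nu_3}\le k^Ce^{2\sigma x^2}.$$
By (4.5), $|f|_{\nu_3}\le\lambda^C\delta$ on $I$, and $|f|_{\nu_3}\le\lambda^C\delta^{1+c}$ for $x\le2x_k$. Therefore
$$[f]^*\le\lambda^C\delta\,e^{-4\sigma x_k^2}.$$

Use (7.3), the Hahn–Banach theorem and the self-adjointness of $\mathcal L$. They give distributions $h=\sum_{|\alpha|\le4}\partial^\alpha h^\alpha$ and $r=\sum_{|\alpha|\le4}\partial^\alpha r^\alpha$ such that
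$$\mathcal Lh+r=f\ \text{ in }D,\qquad[h^\alpha]^*+\delta^{-1}[r^\alpha]^*\le\lambda^C[f]^*.$$
With $I_-=[x_k/2,x_k]$, it follows that
$$\begin{gathered}\|wh^\alpha\|_{L^2(I\times Y)}+\delta^{-1}\|wr^\alpha\|_{L^2(I\times Y)}\le\lambda^Ce^{2\sigma}\delta,\\ \|wh^\alpha\|_{L^2(I_-\times Y)}\le\lambda^Ce^{-2\sigma x_k^2}\delta.\end{gathered}\tag{7.4}$$

*Step 4: regularity in $x$.* For $j\ge0$, let $\mathscr C^j$ be the space of $C^j$ functions of $x$ with values in $w^{-1}H^{-M}(Y)$. Let $\mathscr C^{-j}$ consist of sums of $x$-derivatives, of order at most $j$, of elements of $\mathscr C^0$. The integer $M$ may increase at each of the finitely many operations below. Then $h,r\in\mathscr C^{-5}$. Also $f$ is $O(\lambda^C\delta)$ in $\mathscr C^{10}$ and vanishes on $I_-$.

Fix a bump function of integral one supported in $(x_k/2,x_{k+1})$. Let $\mathcal Ju$ be the $x$-primitive of $u$ whose integral against this bump is zero. The operator $\mathcal J:\mathscr C^j\to\mathscr C^{j+1}$ has norm at most $k^C$, both on $I$ and on $I_-$, and it commutes with restriction to $I_-$. It also preserves the property of vanishing on $D$, because every nonempty $x$-fibre of $D$ is an interval containing $(x_k/2,x_{k+1})$.

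By (2.1), $\mathcal L=\mathcal M\partial_x^2+\mathcal B_1\partial_x+\mathcal B_0$, where the $\mathcal B_i$ are tangential differential operators. Estimate (4.5) controls ten $x$-derivatives of the coefficients. Hence
$$\mathcal L\mathcal J^2\mathcal M^{-1}=1-\mathcal R,\qquad\mathcal R=-(\mathcal B_1\mathcal J+\mathcal B_0\mathcal J^2)\mathcal M^{-1},$$
and $\mathcal R:\mathscr C^j\to\mathscr C^{j+1}$ has norm at most $k^C$ for $-7\le j\le9$.

Put $\tilde r=f-\mathcal Lh\in\mathscr C^{-7}$ and
$$\tilde h=h+\mathcal J^2\mathcal M^{-1}\sum_{i=0}^{16}\mathcal R^i\tilde r.$$
Then $\mathcal L\tilde h=f-\mathcal R^{17}\tilde r\in\mathscr C^{10}$. Solving this equation for $\tilde h''$ raises the regularity of $\tilde h$ one order at a time, from $\mathscr C^{-5}$ to $\mathscr C^{12}$. The same argument applies on $I_-$. On $D$ we have $\tilde r=r$, and hence $\mathcal R^{17}\tilde r=\mathcal R^{17}r$.

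The norm of $w^{-1}H^{-M}$ controls any fixed number of $y$-derivatives in the supremum norm, at a cost $\lambda^C$. So (7.4) yields
$$\|\tilde h\|_{12}\le\lambda^Ce^{2\sigma}\delta,\qquad\|\tilde h\|_{12,I_-\times Y}\le\lambda^Ce^{-2\sigma x_k^2}\delta,$$
$$\|\mathcal L\tilde h-f\|_{10,D}\le\lambda^Ce^{2\sigma}\delta^2.$$

*Step 5: cutting off.* Replacing $\tilde h$ by $\Pi_{\nu_4}\tilde h$ makes a negligible change. Multiply it by a cutoff $\chi(x)$ equal to $0$ for $x\le x_k-3d$ and to $1$ for $x\ge x_k-d$. Then $\chi f=f$, and $[\mathcal L,\chi]$ is supported in $I_-$. Moreover $\Omega_{k+1}\cap\{x\ge x_{k+1}\}\subset D$.

By (4.1), both bounds of the lemma hold with room to spare. Finally, approximate the finitely many Fourier coefficients in $C^{12}$ by smooth functions supported in $x>x_{k+1}$. ∎

## 8. Proof of Theorem 2

**Proof of Proposition 4.** Property (i) holds for $\gamma_{k_0}=\eta$. Given $\gamma_k$, take $E$ from Lemma 5 and $W,h_0,F$ from Lemma 8. Lemma 7 gives $h$ with $\mathcal L_0h=-E-F$ on $|t|\le k$, up to a negligible error. Apply Lemma 9 to $h_1=h_0+h$, and put
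$$W_k=W,\qquad u_k=h_1+h_2,\qquad\gamma_{k+1}=\gamma_k+W_k+u_k.$$
By (4.1), these have the required supports, degrees and sizes.

The supports of $W$ and $\gamma_k-\eta$ are disjoint, so $\mathcal E(\gamma_k+W)=\mathcal E(\gamma_k)+\mathcal E(\eta+W)$. Taylor's formula then gives, in the norm $\|\cdot\|_{10,\Omega_{k+1}}$,
$$\begin{aligned}\mathcal E(\gamma_{k+1})&=\mathcal E(\gamma_k)+\mathcal E(\eta+W)+\mathcal Lu_k+O(\lambda^C\delta^{1.3})\\&=E+\mathcal E(\eta+W)+\mathcal L_0h_0+\mathcal L_0h+O(\delta/\lambda)\\&=O(k^C\delta/\lambda).\end{aligned}$$
By (4.1) this is at most $\delta_{k+1}$. ∎

**Convergence.** By (ii), $\gamma_k$ converges to a limit $\gamma$, together with twelve $x$-derivatives and all their $y$-derivatives. By (4.5), $\gamma$ is Lorentzian, and these derivatives of $\gamma-\eta$ are $O(x^M)$ for every $M$. Lemma 5(b) shows that $G(g[\gamma])=0$ on $\Omega\cap\{x>0\}$.

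Solve (2.1) for $\gamma''$ and differentiate repeatedly. The coefficients grow at most like powers of $1/x$, and $\eta$ is a solution. By induction, $\gamma$ is smooth on $\Omega\cap\{x>0\}$, and every derivative of $\gamma-\eta$ is $O(x^M)$ for every $M$. This proves assertions 1 and 2.

**Nontriviality.** Suppose the Weyl tensor vanishes near a boundary point $(0,t_0,z_0)$. Then $g$ has constant curvature there. Let $\nabla$ be the connection of $\gamma(x)$, and let the index $2$ refer to $z^2$. The Codazzi equation for the level sets of $x$ gives
$$\mathcal Q:=\nabla_t\gamma'_{t2}-\nabla_2\gamma'_{tt}=0$$
near that point.

In the layer $x_{k+1}<x<x_k$ we have $\gamma=\eta+W_k+\sum_{j\ge k}u_j$. Since $(W_k)_{tt}=0$, in this layer
$$\mathcal Q=\partial_t\partial_x(W_k)_{t2}+O(\delta_k^{0.7}).$$
Choose $x$ in the layer with $|\beta'(x)|\ge1$. Fix a test function $\chi(z)$ of integral one supported near $z_0$, and integrate $\mathcal Q(x,t_0,\cdot)$ against $\chi(z)e^{-i\zeta_1\cdot z}$.

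The unpaired wave contributes a term of modulus at least $(\frac12-o(1))\lambda_k\delta_k^{1/2}$. All other frequencies of $W_k$ lie at distance at least $\lambda_k/2$ from $\zeta_1$. After one integration by parts, they contribute $O(k^C\delta_k^{1/2})$. The integral is therefore nonzero for large $k$, a contradiction. This proves assertion 3. ∎
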